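\documentclass{amsart}
\usepackage{amssymb,enumitem}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem*{definition}{Definition}
\newtheorem*{remark}{Remark}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\hW}{\widehat{W}}
\DeclareMathOperator{\Fill}{Fill}
\DeclareMathOperator{\Symp}{Symp}
\DeclareMathOperator{\Ham}{Ham}
\DeclareMathOperator{\Int}{Int}

\begin{document}
\title{On the uniqueness of JSJ decompositions of symplectic fillings}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Christian and Menke showed that a mixed torus in a contact 3-manifold bounds, in every exact filling, a solid torus along which the filling splits. We prove that the complex of all such solid tori is weakly contractible. We also determine exactly when two decompositions give the same filling, answering for every contact manifold a question that Christian asked about torus bundles. As an application, attaching a Weinstein handle along a knot stabilized with both signs changes neither the set of exact fillings nor the weak homotopy type of the compactly supported symplectomorphism group. Hence every finite 2-complex is homotopy equivalent to a Stein surface for which this group is weakly contractible, and every finitely presented group is the symplectic mapping class group of a convex symplectic 4-manifold.
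\end{abstract}
\maketitle

\section{Introduction}
A Liouville domain $W$ induces a contact structure on its boundary, and is called an \emph{exact filling} of that contact manifold. Given a contact manifold, one would like to know whether it has a filling, and then to list its fillings without repetition. One would also like to know the automorphisms of each filling, that is, the group
\[
G(W):=\Symp_c(\hW)
\]
of compactly supported symplectomorphisms of its completion.

For the standard 3-sphere, Gromov and Eliashberg answered all of these questions: the ball is the only filling, and $G(B^4)$ is contractible \cite{Gro,Eli}. The group $G(W)$ has since been computed for $T^*S^2$ \cite{Sei}, for $T^*T^2$ \cite{Wen10}, for $T^*\mathbb{RP}^2$ and $\mathbb{C}^*\times\mathbb{C}$ \cite{Eva}, for the $A_n$ Milnor fibers \cite{Eva,Wu}, and for a punctured plane times $\mathbb{C}$ \cite{LLW}, among other special families. These computations rely on sweeping out the whole manifold by holomorphic curves of genus zero.

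Decomposition theorems need no such global structure. Eliashberg split fillings along spheres in their boundaries \cite{Eli}, and Christian--Menke split them along \emph{mixed tori} \cite{CM}. The latter result, known as the JSJ decomposition, allowed Christian to reduce the fillings of virtually overtwisted torus bundles to those of lens spaces \cite{Chr}, which were then classified up to diffeomorphism in \cite{ER,CL}. It is an existence theorem, however. Unlike its namesake in 3-manifold topology, it comes with no uniqueness statement and says nothing about automorphisms. This paper supplies both.

\subsection{Mixed tori}
Let $T$ be a mixed torus in a closed contact 3-manifold $M$. The slopes on $T$ which meet each dividing curve once are indexed by $k\in\Z$. Cut $M$ along $T$, and close up the left and right sides by tight solid tori with meridians of slopes $a$ and $b$. Call the result $Y_{a,b}$, and put
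\[
Y_k=Y_{k,k},\qquad Z_k=Y_{k,k+1}.
\]
Write $\Fill(M)$ for the set of exact fillings of $M$ up to deformation relative to the boundary. Attaching a round symplectic 1-handle along the cores of the two solid tori gives a map $r_k\colon\Fill(Y_k)\to\Fill(M)$. Attaching a Weinstein 2-handle along the right or the left core in $Z_k$ gives maps
\[
\Fill(Y_k)\xleftarrow{\ u_k\ }\Fill(Z_k)\xrightarrow{\ v_k\ }\Fill(Y_{k+1}).
\]
By \cite{CM}, every filling of $M$ comes from a filling of some $Y_k$. Christian observed that $u_k(V)$ and $v_k(V)$ lead to the same filling of $M$, and asked for a description of all such coincidences when $M$ is a torus bundle \cite[Section 4]{Chr}.

A \emph{wall} in a filling $W$ of $M$ is a solid torus, fibered by symplectic annuli, which spans a parallel copy of $T$. Let $\mathcal{K}(W)$ be the complex whose simplices are tuples of disjoint walls. Precise definitions are in Section~\ref{sec:background}. Our main result is the following.

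\begin{theorem}\label{main}
Let $T$ be a mixed torus in a closed contact 3-manifold $M$.
\begin{enumerate}[label=(\Alph*)]
\item For every exact filling $W$ of $M$, the complex $\mathcal{K}(W)$ is weakly contractible.
\item The maps $r_k$ induce a bijection
\[
\Big(\coprod_{k\in\Z}\Fill(Y_k)\Big)\Big/\!\sim\ \longrightarrow\ \Fill(M),
\]
where $\sim$ is generated by $u_k(V)\sim v_k(V)$ for $V\in\Fill(Z_k)$.
\item If $Y_k$ is exactly fillable for only one $k$, then $r_k$ is a bijection, and the natural homomorphism $G(W')\to G(r_kW')$ is a weak homotopy equivalence for every $W'\in\Fill(Y_k)$.
\end{enumerate}
\end{theorem}

\begin{remark}$ $
\begin{enumerate}
\item Surjectivity in (B) is the theorem of \cite{CM}. We reprove it along the way. The new content of (B) is that Christian's move is the only relation.
\item Nothing is assumed about $M$ away from $T$. It need not be planar, and its fillings may have unbounded topology.
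\item We treat only exact fillings, and we keep track of the identification of the boundary. Forgetting it amounts to dividing $\Fill(M)$ by the contactomorphisms of $M$.
\end{enumerate}
\end{remark}

\begin{corollary}\label{cor:bundles}
Let $M$ be a virtually overtwisted torus bundle. If $M$ is parabolic and fillable, then $\Fill(M)$ has a single element $W$, and $G(W)$ is weakly contractible. If $M$ is hyperbolic, then two exact fillings of the lens spaces of \cite[Theorem 1.1]{Chr} give the same element of $\Fill(M)$ if and only if they are related by finitely many moves $u_k(V)\leftrightarrow v_k(V)$.
\end{corollary}

\subsection{Symplectomorphism groups}
Call a Weinstein 2-handle \emph{doubly stabilized} if it is attached along a Legendrian knot of the form $S_+S_-(L)$.

\begin{theorem}\label{thm:handles}
Attaching a Weinstein 1-handle, or a doubly stabilized 2-handle, induces a bijection between the exact fillings of the old and the new contact boundary. It does not change the weak homotopy type of the topological group $G(W)$.
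\end{theorem}

Some hypothesis on the 2-handle is needed. The group $G(DT^*S^2)$ has infinitely many components \cite{Sei}, and Legendrian surgery on the unknot stabilized twice with the same sign has two fillings \cite{McD90}.

\begin{corollary}\label{cor:gromov}
Let $W$ be built from $B^4$ by 1-handles and doubly stabilized 2-handles. Then $G(W)$ is weakly contractible. Every finite connected 2-complex is homotopy equivalent to such a Stein domain.
\end{corollary}

After one blowup, the group records the homotopy type of $W$.

\begin{corollary}\label{cor:groups}
For $W$ as in Corollary~\ref{cor:gromov}, let $\widetilde W$ be a one-point symplectic blowup of $\hW$. Then $\Symp_c(\widetilde W)$ is weakly equivalent to the loop space $\Omega W$, and
\[
\pi_0\Symp_c(\widetilde W)\cong\pi_1(W).
\]
In particular, every finitely presented group is the compactly supported symplectic mapping class group of a symplectic 4-manifold with a convex end.
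\end{corollary}

\subsection{Strategy}
The proof in \cite{CM} follows a one-parameter family of holomorphic cylinders. We use a different model, in which the analysis reduces to that of embedded spheres and works for every almost complex structure that is standard near infinity.

Near a mixed torus, the end of a filling looks like the end of a cylinder bundle over the plane. The lower ends of the cylinders are defined over the entire plane. The upper ends are defined over the plane minus two points, and all the rest of $M$ is attached at these two punctures. We close up the cylinders over a strip running between the punctures, obtaining spheres of square zero as in \cite{Gro,McD90}. If the strip is conformally wide, the maximum principle and monotonicity keep these spheres away from the rest of $M$. Each arc along the strip which avoids finitely many nodal spheres then gives a wall, and pushing the arc across a nodal sphere is Christian's move.

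The use of vertical curves over a surface in the boundary follows the spinal open books of \cite{LVW}. The complex $\mathcal{K}(W)$ is modeled on Kakimizu's complex of spanning surfaces \cite{Kak} and the semi-simplicial resolutions of \cite{GRW}. The passage from balls to blowups is due to Lalonde--Pinsonnault \cite{LP}.

\section{Background}\label{sec:background}

\subsection{Symplectic fillings of contact manifolds}
Contact manifolds are cooriented, and neither they nor their fillings need be connected. The completion $(\hW,\lambda)$ of an exact filling of $M$ contains the symplectization $SM$, and we put $\omega=d\lambda$. Two fillings define the same element of $\Fill(M)$ if some diffeomorphism of completions is the identity of $SM$ near infinity and preserves $\lambda$ up to the differential of a compactly supported function. By Moser's argument, this is the same as deformation through fillings of $M$.

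We will sometimes apply a Liouville homotopy given by a formula on $SM$ that does not depend on the filling. We call such a homotopy \emph{universal}. Gray's theorem then identifies the old and new sets of fillings.

Objects which are standard near infinity carry the direct limit $C^\infty$ topology, so a compact family of them is standard outside one compact set. We use two classical facts \cite{Gro,Eli,McD91}; see also \cite[Sections 9.4--9.5]{MS}.
\begin{enumerate}[label=(F\arabic*)]
\item Every boundary component of an exact filling is tight.
\item A connected exact filling with the standard $S^3$ as a boundary component has no other boundary. Moreover $\Fill(S^3)=\{B^4\}$, and $G(B^4)$ is contractible.
\end{enumerate}

\subsection{Mixed tori and walls}
A \emph{basic slice} is a tight, minimally twisting $T^2\times I$ whose convex boundary tori have two dividing curves each, with slopes adjacent in the Farey graph. For given boundary data there are exactly two basic slices up to isotopy relative to the boundary, and they are distinguished by the sign of the relative Euler class \cite{Gir,Hon}. A convex torus $T$ is \emph{mixed} if it is the common boundary of two basic slices whose union is not universally tight \cite{CM}.

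Let $F=\R\times(\R/2\pi\Z)$ have coordinates $(p,\theta)$, and let $B=(-1,1)\times\R$ have coordinates $z=(x,y)$. Put
\[
\lambda_0=p\,d\theta-y\,dx .
\]
By Giroux flexibility we may assume that $T$ has a neighborhood, interior to the two slices, whose symplectization is $(B\times F\setminus\{y=p=0\},\lambda_0)$. Here $T$ is given by $x=0$ and its dividing set by $y=0$. We fix this \emph{chart}, and call $x<0$ its left side. The involution $\iota(z,p,\theta)=(z,-p,-\theta)$ preserves $\lambda_0$ and acts by $-1$ on $H_1(T)$.

\begin{definition}
A \emph{wall} of \emph{level} $c\in(-\frac12,\frac12)$ is a properly embedded hypersurface $H\subset\hW$ with a submersion $h\colon H\to\R$, such that the fibers of $h$ are symplectic cylinders, and $H=\{x=c\}$ and $h=y$ outside a compact subset of $\hW$. The fibers are its \emph{leaves}. Its \emph{slope} is the slope on $T$ of the meridian of the solid torus $H$.
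\end{definition}

We give the ruling $\theta=\mathrm{const}$ slope $0$. If an invariant $T\times I$ is filled with slope $k$ on the left and $k'$ on the right, the result is an open book with annular pages and monodromy $\pm(k'-k)$ right-handed Dehn twists. We number the slopes so that the sign is $+$.

Let $\mathcal{W}_k$ be the space of walls of level $0$ and slope $k$. Let $\mathcal{K}(W)$ be the realization of the semi-simplicial space whose $n$-simplices are $(n+1)$-tuples of pairwise disjoint walls of increasing levels. The set of levels is given the discrete topology.

\subsection{Cutting along a wall}
In the language of \cite{GPS}, a wall cuts $\hW$ into a Liouville sector. We recall what this gives, keeping track of the boundary. Fix a smooth function $f$ with $f(p)=0$ for $p\geq\frac12$ and $f(p)=-p$ for $p\leq-\frac12$. The Dehn twist $\tau(p,\theta)=(p,\theta\pm2\pi f'(p))$ changes $p\,d\theta$ by a multiple of $d(f-pf')$, and $f-pf'$ has compact support.

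Let $\mathcal{P}_k$ be the space of proper embeddings $e\colon\R\times F\to\hW$ with $e^*\omega=dp\wedge d\theta$ such that $e(y,\zeta)=(0,y,\zeta)$ for $y\ll0$ or $|p|\gg0$, and $e(y,\zeta)=(0,y,\tau^k\zeta)$ for $y\gg0$. We choose the sign in $\tau$ so that the image is a wall of slope $k$.

\begin{lemma}\label{lem:strict}
The map $\mathcal{P}_k\to\mathcal{W}_k$ is a weak homotopy equivalence.
\end{lemma}
\begin{proof}
Follow the characteristics of a wall from $y\ll0$, using $h$ as time. This gives a parametrization $e$ as above, except that for $y\gg0$ we see a holonomy $\phi\in\Symp_c(F)$, isotopic to $\tau^k$, in place of $\tau^k$. The closed form $e^*\lambda-p\,d\theta$ vanishes on the connected set $\{y\ll0\}\cup\{|p|\gg0\}$, so it has a primitive vanishing there. Thus $\phi\tau^{-k}$ has zero flux and lies in $\Ham_c(F)$. This group is contractible by the theorems of Smale \cite{Sma} and Moser.

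The holonomy map $\mathcal{W}_k\to\Ham_c(F)\tau^k$ has fiber $\mathcal{P}_k$, so it suffices to lift homotopies of compact families. Any compact family of Hamiltonian isotopies of $F$ can be added to the holonomy by replacing the part of the wall over a distant interval of $y$ with the graph $x=K_y(\zeta)$ of a suitable Hamiltonian. If the interval is long, then $K$ is small and the graph stays in the chart.
\end{proof}

For a function $b(x)$ with $b'<1$, put $\sigma_b=-y\,dx+d(by)$. Then $d\sigma_b=dx\wedge dy$, and the Liouville field is $b\,\partial_x+(1-b')y\,\partial_y$.

\begin{proposition}\label{prop:cut}
A wall $H$ of slope $k$ determines $W_H\in\Fill(Y_k)$, which depends only on the isotopy class of $H$, and has the following properties.
\begin{enumerate}
\item $r_k(W_H)=W$. Conversely, $r_k(W')$ contains a wall $H$ of slope $k$ with $(r_kW')_H=W'$.
\item If $\mathcal{W}_k$ is weakly contractible, then there is an inclusion $G(W_H)\to G(W)$ which is a weak homotopy equivalence.
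\end{enumerate}
\end{proposition}
\begin{proof}
A contact isotopy translating $x$ lets us assume that the level is $0$. We may also assume $k=0$. To see this, change the chart near infinity by applying $\tau^k$ to the fibers with $y\gg0$. This preserves $\omega$, $x$ and $y$, and changes $\lambda_0$ by the differential of a function with bounded derivatives. Cutting that function off near $x=\pm1$ gives a universal homotopy, after which the new chart is conical.

Consider a path $e_t$ in $\mathcal{P}_0$. The form $e_t^*(\omega(\dot e_t,\cdot))$ is closed and compactly supported, and $H^1_c(\R\times F)=0$. So $e_t$ extends to a compactly supported Hamiltonian isotopy of $\hW$. The same holds in families, so each orbit map $G(W)\to\mathcal{P}_0$ is a Serre fibration.

By Lemma~\ref{lem:strict} we may take $H$ to be the image of some $e\in\mathcal{P}_0$. The coisotropic neighborhood theorem extends $e$ to a symplectic embedding of a slab $\{|x|<\epsilon\}\times\R\times F$ which agrees with the chart near infinity. After adding to $\lambda$ the differential of a compactly supported function, we have $\lambda=\lambda_0$ on a thinner slab. Cut along $x=0$. To the left side attach $\{x\geq0\}\times\R\times F$ with the form $p\,d\theta+\sigma_b$, where $b=0$ near $0$ and $b=x/2$ for large $x$. Do the same on the right. The result is the completion of a filling $W_H$ of $Y_0$. It depends only on the component of $e$, by the previous paragraph.

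Conversely, the completion of any filling of $Y_0$ contains the distant parts of these two half-spaces in its end. Deform $b$ there so that it vanishes on an interval, cut off what lies beyond, and glue the two slabs. The new boundary is identified with $M$ by deforming $b$ to $0$. This is round 1-handle attachment \cite{Avd}; compare \cite[Section 2]{GPS}. The allowed functions $b$ form a convex set, so the two operations are inverse up to deformation. This proves (1).

The cotangent lift of a diffeomorphism $(-\epsilon,0)\to(-\epsilon,\infty)$, and its mirror image, identify $\hW\setminus H$ with the completion of $W_H$. So $G(W_H)$ is the subgroup of $G(W)$ consisting of maps which are the identity near $H$. By the parametric neighborhood theorem, it is weakly equivalent to the subgroup fixing $H$ pointwise. That subgroup is the fiber of $G(W)\to\mathcal{P}_0$, and (2) follows.
\end{proof}

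The construction is local, so one can cut along several disjoint walls in any order.

\section{Proof of Theorem \ref{main}(A)}

\subsection{A model for mixed tori}
Let $z_0=(-3,0)$ and $z_1=(3,0)$. Take $\sigma=\sigma_b$, with $b=0$ for $|x|\leq\frac32$ and $b=(x\mp3)/2$ for $\pm x\geq2$. Near $z_i$ we have $\sigma=q\,d\varphi$, where $\varphi$ is the polar angle about $z_i$ and $q=|z-z_i|^2/2$.

Let $\chi_i\colon\R^2\setminus\{z_i\}\to\R/2\pi\Z$ be a degree one function of this angle, which vanishes outside a narrow sector around the horizontal ray from $z_i$ pointing away from $B$. Given integers $n_0,n_1$, put $\chi=n_0\chi_0+n_1\chi_1$, and let $D$ be a large square centered at the origin. Let $E$ be the union of
\begin{align*}
E^+&=(\R^2\setminus\{z_0,z_1\})\times\{p\geq1\}, &\lambda&=p\,d\theta+\sigma,\\
E^v&=(\R^2\setminus\Int D)\times F, &\lambda&=p\,d\theta+\sigma+f(p)\,d\chi,\\
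E^-&=\R^2\times\{p\leq-1\}, &\lambda&=p\,d\theta_-+\sigma .
\end{align*}
Here $E^v$ is glued to $E^+$ by the identity, and to $E^-$ by $\theta_-=\theta-\chi$.

The form $d\lambda$ is symplectic, and the fibers over $\R^2$ are symplectic. The Liouville field has $p$-component $p$. Its projection to $\R^2$ differs from the Liouville field of $\sigma$ only on $E^v$, and there by the vector field dual to $(f-pf')\,d\chi$, which is bounded. So for large $D$, the manifold $E$ is the positive half of the symplectization of its boundary. Round the corners of this boundary, and add a torus $\{q=0\}$ at each puncture. We obtain a compact contact manifold $N(n_0,n_1)$, which agrees over $B$ with the chart.

Call $T$ \emph{fibered} if its chart, possibly composed with $\iota$, extends to a contact embedding of some $N(n_0,n_1)$ in $M$.

\begin{lemma}\label{lem:model}
Fix the slopes of two basic slices on either side of $T$. At least two of the four choices of their signs make $T$ fibered, with $N(n_0,n_1)$ contained in the two slices.
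\end{lemma}
\begin{proof}
Let $P_n$ be the part of $N(n,n_1)$ with $x\leq-1$. We first show that $P_2$ lies in a basic slice with the same convex boundary torus. Attach a half-space along $x=-1$, as in Proposition~\ref{prop:cut}. This adds to $P_2$ a standard neighborhood $\nu(L)$ of the Legendrian circle $L=\{y=p=0\}$ in the new half-space. Now deform $b$ to $(x+3)/2$ and $\chi$ to $2\varphi$. The boundary stays contact, nothing changes near the torus $\{q=0\}$, and $L$ stays Legendrian.

At the end of the deformation $\lambda=p\,d\theta+q'\,d\varphi$, where $q'=q+2f(p)$. This is the toric manifold over the cone in the $(p,q')$-plane spanned by $(1,0)$ and $(-1,2)$, with the circles of class $(2,1)$ collapsed over the second ray. So $P_2\cup\nu(L)$ is a rotationally symmetric solid torus with meridian $(2,1)$, and $L$ is a Legendrian longitude of class $(1,0)$ lying over the ray $(0,1)$. Enlarge the cone as far as the ray $(1,-1)$. Its angle is less than $\pi$, so the solid torus remains tight. We can make its boundary convex, with two dividing curves of class $(1,1)$. The complement of $\nu(L)$ is then a minimally twisting $T^2\times I$ with slopes $(1,0)$ and $(1,1)$. It is a basic slice containing $P_2$.

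For general $n$, deform $\chi$ on $E^v$ so that $n-2$ of its turns take place, as a function of $x$ alone, in the region $-\frac32<x<-1$, $y>0$. Then $P_n$ is the union of $P_2$ and a collar foliated by convex tori, across which the ruling changes by $n-2$ twists along the dividing curves. So $P_n$ also lies in a basic slice. As $n$ varies, the outer slope of this slice runs through all Farey neighbors of the dividing slope of $T$.

Attaching the same slice by means of $\iota$ reverses its relative Euler class. By the classification of basic slices, the left slice therefore contains $P_n$ for one choice of sign and $\iota P_n$ for the other. The right side is symmetric. For two pairs of signs, $\iota$ is needed on both sides or on neither, and then $T$ is fibered.
\end{proof}

\subsection{Holomorphic spheres}
In this subsection and the next, $T$ is fibered and $W$ is an exact filling of $M$, so that $E\subset\hW$. Let $M_0$ be the closure of $M\setminus N(n_0,n_1)$. Near $\partial M_0$ the contact form of the model is $d\theta+\rho\,d\varphi$, where $\rho=q/p\geq0$. Extend these coordinates to $\rho\geq-\delta$ in $M_0$, with $\delta\leq\frac12$, and extend the form to a contact form $\alpha$ on $M_0$. Writing $\lambda=p\alpha$ extends $p$ to the symplectization of $M_0$. Put $U^+=E^+\cup([1,\infty)\times M_0)$. The complement of $U^+\cup E^v\cup E^-$ in $\hW$ is relatively compact.

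Fix a large $R$, with $D\subset\{|z|<R\}$. Delete the parts of $U^+$ and $E^-$ where $|p|\geq R$. By symplectic cutting, add a copy $S_-$ of $\R^2$ at $p=-R$, and a copy $S_+$ of the strip $B$ at $p=R$. Nothing is added over the rest of $\{p=R\}$. The result is an open symplectic manifold $X$. Near $S_\pm$ it is the product of $S_\pm$ with the disk $|w|^2\leq2$, where $|w|^2=2(R-|p|)$. The fibers of $E^v$ over $B$ close up to spheres. Their class $A$ satisfies
\[
A\cdot A=0,\qquad c_1(A)=2,\qquad A\cdot S_\pm=1 .
\]
By Stokes' theorem, a closed surface $C\subset X$ has area
\begin{equation}\label{eq:area}
\int_C\omega=2\pi R\,(C\cdot S_++C\cdot S_-).
\end{equation}

Fix $\Lambda>128R$, and let $j$ be the complex structure of the flat metric $\Lambda^2dx^2+\Lambda^{-2}dy^2$ on $\R^2$. Let $O\subset X$ be the union of $\{|p|\geq R-1\}$, $S_\pm$ and $\{|z|\geq R\}$.

\begin{lemma}\label{lem:J}
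There is a tame almost complex structure $J_0$ on $O$ such that
\begin{enumerate}
\item on $\{|z|\geq R\}$, the projection to $(\R^2,j)$ is holomorphic;
\item on $S_\pm\times\{|w|^2\leq2\}$, it is the product of $j$ and the standard structure on the disk;
\item the function $t=-\frac12\log(R-p)$ is plurisubharmonic on $\{R-1<p<R\}\subset U^+$.
\end{enumerate}
\end{lemma}
\begin{proof}
On $\{|z|\geq R\}$, lift $j$ to the $\omega$-orthogonal complements of the fibers. On the fibers use a complex structure which is standard in $w$ for $|p|\geq R-1$. On $O\cap E^\pm$ use the product structure, with $j$ changed near the punctures of $E^+$ so that $j\partial_q=\partial_\varphi$. Put $a=t'(p)\geq\frac12$. On $O\cap E^+$ we then have $J_0\partial_p=a\,\partial_\theta$ and $-dt\circ J_0=d\theta$.

On $-\delta\leq\rho\leq0$ use coordinates $(p,\theta,q,\varphi)$ with $q=p\rho$, so that $\omega=dp\wedge d\theta+dq\wedge d\varphi$. Choose functions $\beta(\rho)$ and $\gamma(\rho)$ with values in $[-\delta,0]$, equal to $\rho$ near $-\delta$ and to $0$ near $0$. We require $\beta'\geq0$, and $\gamma=\rho$ wherever $\beta'\neq0$. Set
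\[
e_1=\partial_p+\gamma\,\partial_q,\quad e_2=\partial_\theta,\quad e_3=\partial_q,\quad e_4=\partial_\varphi-\beta\,\partial_\theta,
\]
and define $J_0e_1=ae_2$ and $J_0e_3=e_4$. For $v=\sum v_ie_i\neq0$,
\[
\omega(v,J_0v)=av_1^2+\frac{v_2^2}{a}+v_3^2+v_4^2+(\gamma-\beta)\Big(v_1v_3+\frac{v_2v_4}{a}\Big)>0,
\]
because $|\gamma-\beta|<2\sqrt a$. Also $-dt\circ J_0=d\theta+\beta\,d\varphi$. The differential of this form takes the value $\beta'(v_3^2+v_4^2)/p\geq0$ on $(v,J_0v)$.

Near $\rho=-\delta$, the structure $J_0$ preserves $\ker\alpha$ and sends the coordinate field $\partial_p$ of the symplectization to $a$ times the Reeb field. Extend it over the rest of $M_0$ with these properties, compatibly with $d\alpha$. There $-dt\circ J_0=\alpha$, so (3) holds.
\end{proof}

Call a tame almost complex structure on $X$ \emph{admissible} if it equals $J_0$ on $O$. These structures form a contractible space. Let $B_0=\{|x|\leq\frac12\}\subset S_+$.

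\begin{lemma}\label{lem:confine}
There is a compact set $X_0\subset X$ with the following property. Let $J$ be admissible, and let $C$ be a connected, closed, possibly nodal $J$-holomorphic curve which meets $B_0$ and has $C\cdot S_\pm=1$. Then $C$ lies in $X_0$ or is a fiber over a point with $|z|>R$.
\end{lemma}
\begin{proof}
If $C$ meets $\{|z|>R\}$, then $|z|$ attains a maximum on $C$ there. By the open mapping theorem, $C$ is a fiber. Assume that this does not happen.

Let $C'$ be a component of $C\cap(\{p>R-\frac12\}\cup S_+)$. If $C'$ missed $S_+$, then $t$ would attain a maximum on $C'$, and so would be constant there. This would make $C'$ open and closed in $C$, although $C$ meets $S_+$. So there is only one component $C'$, and it contains the point $C\cap S_+\in B_0$.

Suppose that $C'$ leaves the part of $B\times\{|w|<1\}$ where $|x|<\frac34$. Then it meets every level of $x$ in an interval of length $\frac14$, which has metric length $\Lambda/4$. So there are at least $\Lambda/2$ disjoint Euclidean balls of radius $\frac14$ in $B\times\{|w|^2<2\}$ with centers on $C$. By monotonicity, $C$ has area at least $\pi/16$ in each. Its total area is $4\pi R$ by \eqref{eq:area}, and this contradicts $\Lambda>128R$.

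Thus $C$ avoids $\{|z|>R\}$, and has $p\leq R-\frac12$ except over $\{|x|\leq\frac34\}$. These conditions define a compact subset of $X$.
\end{proof}

\begin{proposition}\label{prop:spheres}
For every admissible $J$ and every $z\in B_0$, there is a unique stable $J$-holomorphic curve $C_z$ of genus zero and class $A$ through $z$. These curves are pairwise disjoint. For all but finitely many $z$, the curve $C_z$ is an embedded sphere. Otherwise it consists of two exceptional spheres meeting once, one intersecting $S_+$ and the other $S_-$. The pairs $(J,z)$ for which $C_z$ is a sphere form an open set. Over this set the spheres vary smoothly and, for fixed $J$, form a foliation transverse to $S_\pm$.
\end{proposition}
\begin{proof}
Lemma~\ref{lem:confine} allows us to use Gromov compactness. By \eqref{eq:area}, each nonconstant component of a curve of class $A$ meets $S_+\cup S_-$. By positivity of intersections there are at most two such components, and they are simple. If there is one, it is embedded by adjunction.

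Suppose that there are two, with classes $A_\pm$ and a total of $d$ double points. Adding their adjunction formulas gives $A_+\cdot A_-=1-d$. The curve is connected, so $d=0$ and $A_+\cdot A_-=1$. Both components miss a distant fiber, so $A\cdot A_\pm=0$ and $A_\pm^2=-1$.

Each class $A_\pm$ has at most one irreducible representative, and $A\cdot A=0$. Hence distinct curves of class $A$ are disjoint. A limit of nodal curves is nodal with the same classes, so for fixed $J$ only finitely many of them meet $B_0$. An embedded sphere with trivial normal bundle is automatically regular, and its deformations foliate a neighborhood \cite{HLS,McD90}. So the points lying on smooth spheres form an open and closed subset of the complement in $B_0$ of the finitely many \emph{nodal values}. This complement is connected, and the subset contains all points with $|z|>R$.
\end{proof}

\subsection{From spheres to walls}
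A \emph{good arc} of level $c$ for $J$ is a proper embedding $\ell\colon\R\to\Int B_0$ which avoids the nodal values and satisfies $\ell(y)=(c,y)$ for large $|y|$. The spheres $C_{\ell(y)}$ sweep out a hypersurface in $X$. If near $S_\pm$ each $C_{\ell(y)}$ is the fiber over $(c,y)$, we can remove $S_\pm$ and continue by fibers to get a wall in $\hW$. In that case we call the hypersurface \emph{straight}.

\begin{lemma}\label{lem:straighten}
Let $J_s$ be a family of admissible structures over a finite simplicial complex $K$. Let $\ell_i(s)$ be families of good arcs over finitely many subcomplexes $K_i$, disjoint wherever they are simultaneously defined. Then the corresponding hypersurfaces can be deformed near $S_\pm$, continuously in $s$, to disjoint straight ones with symplectic leaves. No change is needed over a subcomplex on which they are all straight already. In particular, a good arc determines a wall whose isotopy class is locally constant in $(J,\ell)$.
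\end{lemma}
\begin{proof}
We describe the change near $S_-$. The change near $S_+$ is the same, with $B$ in place of $\R^2$. For $|w|\leq\epsilon$, the sphere $C_{\ell(y)}$ is a graph
\[
z=m(y)+g(y,w),\qquad g(y,0)=0 .
\]
Here $g$ is holomorphic in $w$ and vanishes for large $|y|$, and $m$ is an embedded arc equal to $(c,y)$ for large $|y|$. We can take $\epsilon$ and all estimates uniform in $s$ and $y$.

First replace $g$ by $\kappa(|w|)g$, where $\kappa$ increases from $0$ near $0$ to $1$ near $\epsilon$, with $|r\kappa'(r)|\leq\eta$. Since $g=O(|w|)$, the pullback of $dx\wedge dy$ to a leaf becomes $\kappa^2g^*(dx\wedge dy)$ plus $O(\eta)$ times the area form of the disk. The first term is nonnegative, so the leaves remain symplectic for small $\eta$. For fixed $w$, the new arcs are $C^1$-close to the arcs $m$. So for small $\epsilon$ the hypersurfaces remain embedded and disjoint. They are now given by $z=m(y)$ for $|w|\leq\epsilon'$.

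Next choose an isotopy $m^r$, $0\leq r\leq\epsilon'$, of disjoint arcs which are standard at infinity, equal to the vertical lines for $r$ near $0$ and to $m$ for $r$ near $\epsilon'$. Replace each leaf by $z=m^{|w|}(y)$. Along a leaf, $z$ depends only on $|w|$. So $dx\wedge dy$ pulls back to zero and the leaf is symplectic. The hypersurfaces are now straight.

By Smale's theorem, the space of tuples of disjoint proper arcs with prescribed vertical ends is weakly contractible. So the isotopies $m^r$ can be chosen by induction over the simplices of $K$, using over each simplex the arcs defined on all of it. They can be taken constant over the given subcomplex, and they are unique up to homotopy.
\end{proof}

\subsection{Conclusion}
\begin{lemma}\label{lem:mixed}
Every mixed torus is fibered.
\end{lemma}
\begin{proof}
By Proposition~\ref{prop:spheres} and Lemma~\ref{lem:straighten}, a fibered torus bounds a solid torus in every exact filling. Fix the slopes of the two basic slices. Two of the four pairs of signs arise by perturbing a $T^2$-invariant contact structure, and these are universally tight. They twist by less than $2\pi$, so they embed in $T^3=\partial DT^*T^2$ with $T$ homologous to the zero section. Hence they are not fibered. By Lemma~\ref{lem:model}, the other two pairs are fibered, and a mixed torus has one of these pairs.
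\end{proof}

\begin{proof}[Proof of Theorem \ref{main}(A)]
Consider a map $S^{n-1}\to\mathcal{K}(W)$, written as $s\mapsto\sum_ct_c(s)H_c(s)$. Only finitely many levels $c$ occur. Replacing the weights by the normalization of $\max(t_c-\epsilon,0)$ changes the map by a homotopy. We may then assume that $t_c$ is supported in the interior of a subcomplex $K_c\subset S^{n-1}$ over which $H_c$ is defined, and that the walls are disjoint over intersections of these subcomplexes.

Choose $R$ so large that all these walls are standard on $O$. Tame complex structures preserving a given oriented symplectic plane form a contractible space. So, simplex by simplex, we can choose admissible $J_s$ which make the leaves of $H_c(s)$ holomorphic for $s\in K_c$. Extend $J_s$ over $D^n$. By uniqueness, the closed-up leaves of $H_c(s)$ are the spheres $C_{(c,y)}$. Thus the line $x=c$ is good for $s\in K_c$, and hence for nearby $s\in D^n$.

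Every interior point of $D^n$ has a neighborhood over which some vertical line of a new level is good. After subdivision, we get subcomplexes $\widetilde K_c\subset D^n$ whose interiors cover $D^n$, such that $x=c$ is good over $\widetilde K_c$. We arrange that $\widetilde K_c\cap S^{n-1}$ is $K_c$ for the old levels and is empty for the new ones. Extend the weights to a subordinate partition of unity. Lemma~\ref{lem:straighten}, applied relative to $S^{n-1}$, gives disjoint walls over the $\widetilde K_c$ which extend the given ones. This extends the map over $D^n$.
\end{proof}

\section{Distinct decompositions of fillings}
Splitting $M$ along two parallel copies of $T$, with slopes $k$ and $k+1$, gives $Z_k\sqcup S^3$. The two cores in $S^3$ are standard Legendrian unknots. A round 1-handle along two knots is the same cobordism as a Weinstein 1-handle followed by a 2-handle along their connected sum (\cite[Section 7.2]{Avd}, \cite[Section 4]{Chr}). So for $V\in\Fill(Z_k)$, reattaching the right round handle to $V\sqcup B^4$ gives $u_k(V)$, and reattaching the left one gives $v_k(V)$. Reattaching both shows that
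\[
r_k\circ u_k=r_{k+1}\circ v_k,
\]
which is Christian's relation. Thus the map in Theorem~\ref{main}(B) is well defined.

\begin{lemma}\label{lem:cross}
Let $\ell$ and $\ell'$ be disjoint good arcs for $J$, with $\ell$ on the left and exactly one nodal value between them. Then their walls $H$ and $H'$ have slopes $k$ and $k+1$ for some $k$. Moreover $W_H=u_k(V)$ and $W_{H'}=v_k(V)$ for some $V\in\Fill(Z_k)$.
\end{lemma}
\begin{proof}
By Lemma~\ref{lem:straighten} we may take $H$ and $H'$ disjoint. Near a pair of exceptional spheres meeting once, the family $C_z$ has the topology of a Lefschetz fibration near a singular fiber \cite[Appendix A]{Wen18}. Here the vanishing cycle separates the point on $S_+$ from the point on $S_-$. So the holonomies of the two walls differ, up to isotopy, by one Dehn twist of the cylinder, and their slopes satisfy $k'-k=\pm1$.

Cutting along both walls gives a filling of $Y_{k,k'}\sqcup S$, where $S$ is the annular open book with $k'-k$ right-handed twists. By (F1), $k'=k+1$ and $S$ is the standard $S^3$. By (F2), the filling is $V\sqcup B^4$ for some $V\in\Fill(Z_k)$. Regluing along $H'$ or along $H$ gives the two equalities.
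\end{proof}

\begin{proof}[Proof of Theorem \ref{main}(B)]
Every filling contains a wall, so the map is surjective by Proposition~\ref{prop:cut}. By the same proposition, injectivity means that $W_{H_0}\sim W_{H_1}$ for any two walls $H_0,H_1$ in one filling $W$.

Choose $R$ large, and admissible structures making the leaves of $H_0$, respectively $H_1$, holomorphic. Join them by a path $J^s$ of admissible structures. Fix $s$ and two good vertical lines. If no nodal value lies between the lines, their walls are isotopic. Otherwise insert disjoint good arcs so that consecutive arcs have exactly one nodal value between them, and apply Lemma~\ref{lem:cross}. In either case the two lines give equivalent fillings. So $J^s$ determines one equivalence class. A good line stays good for nearby $s$, so this class is locally constant. It contains $W_{H_0}$ when $s=0$ and $W_{H_1}$ when $s=1$.
\end{proof}

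\begin{proof}[Proof of Theorem \ref{main}(C)]
No $Z_j$ is fillable, since otherwise both $Y_j$ and $Y_{j+1}$ would be. So $r_k$ is a bijection by (B). Every wall has slope $k$, so by Lemma~\ref{lem:cross} no admissible $J$ has a nodal value in $\Int B_0$. The line $x=0$ is therefore always good. The proof of (A), using this one level, extends any map $S^{n-1}\to\mathcal{W}_k$ over $D^n$. Now apply Proposition~\ref{prop:cut}(2).
\end{proof}

\section{Symplectomorphism groups of fillings}

\begin{proof}[Proof of Theorem \ref{thm:handles}]
First consider a round 1-handle attached along stabilizations $L_0,L_1$ of disjoint Legendrian knots $L_0',L_1'$. Its belt torus $T$ lies between the basic slices $\nu(L_i')\setminus\nu(L_i)$. Whether $T$ is mixed depends only on the two signs of stabilization. Suppose that it is mixed.

The original contact manifold is $Y_0$. For $k\neq0$, the manifold $Y_k$ is obtained from it by contact $(+1/|k|)$-surgery on one $L_i$ and contact $(-1/|k|)$-surgery on the other. Let $\mu$ and $l$ be the meridian and contact longitude of the first knot. Its basic slice realizes every dividing slope from $l$ to $l+\mu$, including the new meridian $|k|l+\mu$. So $Y_k$ is overtwisted. By (F1) and Theorem~\ref{main}(C), this round handle gives a bijection on fillings and a weak equivalence of groups.

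Now consider a 2-handle attached to $W$ along $S_+S_-(L)$. It is the same as a round handle attached to $W\sqcup B^4$ along $S_+(L)$ and a once-stabilized unknot, with the sign chosen so that the connected sum is $S_+S_-(L)$. The belt torus is $\partial\nu(S_+L)$, and the two slices are $\nu(L)\setminus\nu(S_+L)$ and $\nu(S_+L)\setminus\nu(S_+S_-L)$. They have opposite signs, so the torus is mixed, as observed in \cite{CM}. By (F2), the extra ball affects neither the set of fillings nor the weak homotopy type of the group. This proves the theorem for 2-handles.

Finally, let $W'$ be obtained from $W$ by attaching a 1-handle. Place a small once-stabilized unknot at each foot, with signs as in the previous paragraph. Their connected sum across the handle is doubly stabilized. Attach a 2-handle to $W'$ along it, and call the result $W''$. Then $W''$ is also obtained from $W$ by a round handle of the kind considered first. So both $\Fill(\partial W)\to\Fill(\partial W'')$ and $\Fill(\partial W')\to\Fill(\partial W'')$ are bijections, and hence so is $\Fill(\partial W)\to\Fill(\partial W')$. Likewise we have weak equivalences $G(W)\to G(W'')\leftarrow G(W')$.
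\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:gromov}]
Start from (F2), and apply Theorem~\ref{thm:handles} to one handle at a time. Given a finite connected 2-complex, we may assume that it has one vertex. Represent the attaching maps of its 2-cells by a Legendrian link in $\#^nS^1\times S^2$, and stabilize each component with both signs. This does not change the homotopy type of the handlebody.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:bundles}]
In the fillable parabolic case, \cite[Section 3.2]{Chr} gives a mixed torus for which exactly one $Y_k$ is tight, namely $S^1\times S^2$. Apply Theorem~\ref{main}(C), together with Theorem~\ref{thm:handles} for $S^1\times B^3$. In the hyperbolic case, the lens spaces of \cite[Section 3.3]{Chr} are the tight manifolds $Y_k$ for a mixed fiber. Apply Theorem~\ref{main}(B).
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:groups}]
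Let $\mathcal{B}_r$ be the space of symplectic embeddings of the closed ball of radius $r$ in $\hW$, and let $\phi^t$ be the Liouville flow. For $0<s\leq1$, the map $\psi\mapsto\phi^{2\log s}\circ\psi(\,\cdot\,/s)$ is a homeomorphism $\mathcal{B}_r\to\mathcal{B}_{sr}$. Letting the scaling factor run from $s$ to $1$ shows that it is homotopic to restriction. So all restriction maps are homotopy equivalences. By the parametric Darboux theorem, $\mathcal{B}_r$ is weakly equivalent to the symplectic frame bundle of $\hW$, and hence $\mathcal{B}_r/U(2)$ is weakly equivalent to $W$.

By isotopy extension, $G(W)\to\mathcal{B}_r/U(2)$ is a Serre fibration. Its total space is weakly contractible. So the stabilizer $\Gamma$ of a ball is weakly equivalent to $\Omega W$, and $\pi_0\Gamma\cong\pi_1W$ as groups. Let $\Sigma\subset\widetilde W$ be the exceptional sphere obtained by blowing up this ball. The local argument of \cite[Section 2]{LP} gives a weak equivalence between $\Gamma$ and the subgroup of $\Symp_c(\widetilde W)$ preserving $\Sigma$.

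It remains to compare this subgroup with $\Symp_c(\widetilde W)$. Since $\hW$ is exact, a class $C\in H_2(\widetilde W)$ has area $-\pi r^2\,C\cdot\Sigma$. So $\pi r^2$ is the least positive area, and exceptional spheres of this area cannot degenerate. The maximum principle keeps holomorphic spheres in a compact set. By automatic regularity, the class of any such exceptional sphere has a unique embedded representative for every tame $J$ which equals a fixed cylindrical structure near infinity. Its intersection number with $\Sigma$ is $-1$, so by positivity of intersections its class is $[\Sigma]$.

Thus every element of $\Symp_c(\widetilde W)$ preserves $[\Sigma]$. As in \cite[Section 2]{LP}, the space of embedded symplectic spheres in this class is weakly equivalent to the space of such $J$, which is contractible. The group acts transitively on these spheres by isotopy extension, so it is weakly equivalent to the stabilizer of $\Sigma$. The last assertion of the corollary follows by taking $W$ homotopy equivalent to a presentation complex.
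\end{proof}

\end{document}
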